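\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{Rk}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conventions}[theorem]{Conventions}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\Gm}{\mathbb G_m}

\begin{document}
\title{Lowering the Hilbert-Samuel function\\ in large characteristic}
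\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cX$ be a closed subscheme, possibly non reduced, of a smooth variety of dimension $n$ over a perfect field of characteristic $p>20^{2n+2}$. We prove that its Hilbert-Samuel function becomes locally constant after finitely many weighted blowing ups along permissible subschemes. No bound on degrees or multiplicities is assumed. We also obtain functorial principalization of ideals, and resolution of singularities in dimension $d$ for $p>20^{2d+4}$.
\end{abstract}

\section{Introduction}

Hironaka's approach to desingularization consists in blowing up regular subschemes along which the given scheme is normally flat \cite{H1}. Such blowing ups do not increase the Hilbert-Samuel function \cite{B,S}. Cossart, Piltant and Schober identified the point where the process has to stop: the function is locally constant exactly when the reduced scheme is regular and the scheme is normally flat along it \cite[Theorem~1.1]{CPS}. This point can be reached in characteristic zero \cite{H1} and in dimension at most two \cite{CoJS}. We show that, if weights are allowed, it can be reached as soon as the characteristic exceeds an exponential function of the ambient dimension.

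\begin{theorem}\label{th:HS}
Let $\cZ$ be a smooth variety of dimension at most $n$ over a perfect field of characteristic $p>20^{2n+2}$, and let $\cX\subset\cZ$ be a closed subscheme. There is a sequence of weighted blowing ups
$$\cZ=\cZ_0\longleftarrow\cZ_1\longleftarrow\cdots\longleftarrow\cZ_r$$
such that the strict transforms $\cX_i$ of $\cX$ have the following properties.
\begin{enumerate}
\item The support of the centre in $\cZ_i$ is smooth and contained in $\cX_i$, and $\cX_i$ is normally flat along it. It does not meet the open set where the Hilbert-Samuel function of $\cX_i$ is locally constant.
\item The Hilbert-Samuel function of $\cX_r$ is locally constant. Hence $(\cX_r)_{red}$ is smooth and $\cX_r$ is normally flat along it.
\end{enumerate}
\end{theorem}

The $\cZ_i$ are smooth stacks with finite diagonalizable stabilizers; their construction is recalled in Section~\ref{sec:proof}. The same method gives the two following statements, the second of which involves schemes only.

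\begin{theorem}\label{th:princ}
With $\cZ$ and $p$ as above, every non-zero ideal $I\subset\mathcal O_\cZ$ becomes invertible after a sequence of weighted blowing ups with centres over $V(I)$. The sequence commutes with surjective smooth morphisms between smooth varieties of dimension at most $n$.
\end{theorem}

\begin{cor}\label{cor:res}
Let $k$ be a perfect field of characteristic $p$.
\begin{enumerate}
\item If $\cX$ is reduced in Theorem~\ref{th:HS}, there is a projective birational morphism from a smooth scheme onto $\cX$ which is an isomorphism over the smooth locus.
\item If $p>20^{2d+4}$, every integral quasi-projective $k$-scheme of dimension $d$ has a projective resolution of singularities.
\end{enumerate}
\end{cor}

In positive characteristic, resolution is known in dimension three \cite{CP}. Recently, Perry and Schreieder \cite{PS} obtained resolution when $p$ exceeds a bound depending only on the dimension, by a global method based on Jung presentations. This is the closest earlier result. Our proof is independent of theirs. To our knowledge, the permissible centres, the non reduced case, the functoriality and the singly exponential bound are new. We do not solve the problem in small characteristic, and we do not claim that the exceptional divisor has normal crossings.

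In characteristic zero, resolution by weighted blowing ups is due to Abramovich, Temkin and W{\l}odarczyk \cite{ATW} and to McQuillan \cite{Mc}. We follow their general scheme, in the cobordant form of \cite{W}. They optimize the weights lexicographically, and in characteristic $p$ the resulting centres do not glue (Remark~\ref{rk:ex}). We minimize instead a convex norm of the weights, as Kempf does in invariant theory \cite{K}.

The main difficulty is the absence of maximal contact. Its substitute is Theorem~\ref{th:ineq}: a centre which is not defined by coordinates at the given point, for instance because it moves or has singular support, is strictly worse than the best centre at that point. Section~\ref{sec:inv} introduces the invariants. In Section~\ref{sec:ineq} we prove the inequality by eliminating one variable with the classical covariants of binary forms. The theorems are deduced in the last section.

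\begin{conventions}
Until the descent argument in Section~\ref{sec:proof}, $k$ is an uncountable algebraically closed field of characteristic $p$. Coordinates of $R=k[[x_1,\ldots,x_n]]$ are regular systems of parameters, $\fm$ is the maximal ideal, and $D^\beta$ denotes the Hasse-Schmidt derivatives. The value of an ideal is the least value of its elements. For a vector $w$ we put $|w|=\sum w_i$.
\end{conventions}

\section{Centres and their invariants}\label{sec:inv}

Fix real numbers $\lambda_1\geq\cdots\geq\lambda_n>0$. For $w\in\mathbb R^n_{\geq0}$, let $\|w\|=\sum\lambda_iw_i$, where the $w_i$ have been put in decreasing order. This function is convex and increasing.

\begin{definition}
A {\em centre} on $R$ is a valuation $v$ which is monomial in some coordinates $y$, with weights $w_i=v(y_i)\geq0$. Its {\em support} is $V(y_i: w_i>0)$. We put $\|v\|=\|w\|$ and, for a non-zero ideal $I$,
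$$\mu(I)=\sup_{v\neq0}\frac{v(I)}{\|v\|}.$$
A centre attaining the supremum is called {\em optimal}.
\end{definition}

The weights depend only on $v$, by Lemma~\ref{lem:der}(2) below. We will use Maclagan's theorem \cite{Ma}: antichains of monomial ideals in $n$ variables are finite. Consequently, in any infinite sequence of monomial ideals some term contains a later one.

\begin{lem}\label{lem:exist}
Every non-zero proper ideal has an optimal centre. The set of all values $\mu(I)$ is well ordered.
\end{lem}

\begin{proof}
We have $0<\mu(I)\leq\ord(I)/\lambda_1$. Take centres with $v(I)=1$ whose norms tend to $1/\mu(I)$ and whose weights converge to some $w$. We look for coordinates $y$ in which given generators of $I$ contain no monomial $y^\gamma$ with $\gamma\cdot w<1$. This is a countable system of polynomial equations in countably many unknowns, and every finite subsystem has a solution. As $k$ is uncountable, the whole system has one.

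Let $\fa$ be generated by the monomials occurring in $I$ in these coordinates. Then $\mu(\fa)=\mu(I)$. Since $\mu$ reverses inclusions, the second assertion follows from Maclagan's theorem.
\end{proof}

The next notion covers centres at nearby points, families of centres and pairs of centres.

\begin{definition}
A {\em branch} is a $k$-algebra homomorphism $R\to C=L[[s,y_1,\ldots,y_n]]$, where $L$ is a field and $(\partial x_i/\partial y_j)$ is invertible, together with a monomial valuation on $C$ with non-negative values. The values $w_i$ of the $y_i$ are its weights. A {\em virtual centre} $K$ is a finite non-empty family of branches with the same weights $w$. For $f\in R$, $K(f)$ is the least value of $f$ on the branches. We put $\|K\|=\|w\|$ and define the {\em deficiency}
$$E_x(K)=|w|-\sum_iK(x_i),\qquad E(K)=\min_xE_x(K),$$
where $x$ runs over the coordinates of $R$.
\end{definition}

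The minimum exists because the values of $K$ form a discrete set and $E_x(K)\geq0$ by the next lemma. For a branch, let $h_i=x_i-x_i|_{y=0}$, so that $C=L[[s,h]]$. The derivatives $D^\beta$ with respect to $h$ extend those of $R$, because $R$ is spanned over $R^q$ by monomials in $x$, for every power $q$ of $p$.

\begin{lem}\label{lem:der}
Let $K$ be a branch with weights $w_1\geq\cdots\geq w_n$, and let $x$ be coordinates of $R$.
\begin{enumerate}
\item For general $c_2,\ldots,c_n\in k$, one can change $y_2,\ldots,y_n$, without changing $K$, so that $x_j-c_jx_1\in L[[s,y_2,\ldots,y_n]]$ for all $j\geq2$.
\end{enumerate}
Suppose further that $K(x_i)\geq u_i$ with $u_1\geq\cdots\geq u_n\geq0$, and put $E=|w|-|u|$.
\begin{enumerate}\setcounter{enumi}{1}
\item We have $u_i\leq w_i$ for all $i$.
\item For $g\in C$ we have $K(D^\beta g)\geq K(g)-\beta\cdot u-|\beta|E$.
\item If $E=0$, then $K$ is monomial in $(s,h)$, and its restriction to $R$ is the centre with coordinates $x$ and weights $u$.
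\end{enumerate}
\end{lem}

\begin{proof}
For general $c$, the elements $s$, $y_1$ and $h'_j=h_j-c_jh_1$ are coordinates of $C$. Write $y_j=y_j'(s,h')+y_1g_j$. As $w_1$ is the largest weight, we may replace $y_j$ by $y'_j$. This proves (1).

Substitutions $x_j\mapsto x_j-cx_i$ with $i<j$ preserve the hypothesis on $u$. Iterating (1) and multiplying the $y_j$ by units, we reach
\begin{equation}\label{eq:tri}
x_j=y_j+\varphi_j(s,y_{j+1},\ldots,y_n).
\end{equation}
Hence $w_j\geq u_j$ and $K(\varphi_j)\geq u_j$, which gives (2).

Let $T:C\to C[[H]]$ be the translation $x\mapsto x+H$, and give $H_i$ the weight $u_i+E$. Assertion (3) says that $T$ does not lower weights; this is unaffected by the above substitutions. Put $S_j=\sum_{i<j}(w_i-u_i)$. By descending induction, $Ty_j-y_j=H_j-(T\varphi_j-\varphi_j)$ has weight at least $u_j+S_{j+1}=w_j+S_j$. This proves (3).

If $E=0$, then by (3) the coefficient of $h^\beta$ in $g$ has value at least $K(g)-\beta\cdot u$. If $x^\beta$ occurs in $f\in R$, then $D^\beta f$ is a unit, so $K(f)\leq\beta\cdot u$. The opposite inequalities in (4) are clear.
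\end{proof}

\begin{definition}
Fix $A=k[[x_2,\ldots,x_n]]\subset R$. Coordinates of $R$ are {\em triangular} if the last $n-1$ of them are coordinates of $A$. A centre is triangular if it is monomial in triangular coordinates. A virtual centre $K$ is triangular if each branch maps $A$ to $L[[s,y_2,\ldots,y_n]]$ and gives $y_1$ the same weight $a$; it then induces a virtual centre $K'$ on $A$. We put
$$\|K\|_A=\lambda_1a+\|K'\|,$$
where norms on $A$ are taken with $(\lambda_2,\ldots,\lambda_n)$. We let $E_A(K)$ be the minimum of $E_x(K)$ over triangular coordinates.
\end{definition}

Here $a$ need not be the largest weight, so $\|K\|_A$ may be smaller than $\|K\|$. The next lemma uses the Cartier operator in the way familiar from test ideals \cite{HY}. Its point is the factor $1/2$.

\begin{lem}\label{lem:frob}
Let $K$ be triangular, let $x$ be triangular coordinates with $E_x(K)=E_A(K)=E$, and put $u_i=K(x_i)$. Then $K\leq v$ on $R$, where $v$ is monomial in $x$ with weights $(u_1+E/2,u_2+E,\ldots,u_n+E)$.
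\end{lem}

\begin{proof}
Let $0\neq f\in\fm$, and let $x^\gamma$ be its least monomial for a monomial order refining $v$. Put $M=\gamma_1/2+\gamma_2+\cdots+\gamma_n$. For a power $q$ of $p$, let
$$N=\lfloor(q-1)/M\rfloor,\qquad\alpha=(2q-1,q-1,\ldots,q-1)-N\gamma\in\mathbb N^n.$$
Then $D^{(q-1,\ldots,q-1)}(x^\alpha f^N)=g^q$, where $x_1$ occurs in $g\in R$. Either $g$ is a unit or $(g,x_2,\ldots,x_n)$ are triangular coordinates. In both cases $K(g)\leq u_1$.

On a branch, the operators $D^{(q-1,\ldots,q-1)}$ with respect to $h$ and to $y$ both generate the dual of $C$ over $L[[s,y_1^q,\ldots,y_n^q]]$. So they differ by premultiplication by a unit, and lower values by at most $(q-1)|w|$. Therefore
$$qu_1\geq\alpha\cdot u+NK(f)-(q-1)|w|,$$
that is, $N(K(f)-\gamma\cdot u)\leq(q-1)E$. Letting $q\to\infty$ gives $K(f)\leq\gamma\cdot u+ME=v(f)$.
\end{proof}

\section{Covariants and their application to virtual centres}\label{sec:ineq}

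Put $\lambda_{n+1}=0$ and
$$\sigma=\min_{1\leq i\leq n}(\lambda_i-5\lambda_{i+1}),\qquad\theta=\lambda_1/p,\qquad\Lambda'=\lambda_2+\cdots+\lambda_n.$$
If $\sigma>0$, then $\Lambda'<\lambda_1/4$. We prove the two following statements together, by induction on $n$.

\begin{theorem}\label{th:ineq}
Assume that $\kappa=4^{-n}\sigma-13\theta>0$. If $v(I)\leq\|v\|$ for every centre $v$, then for every virtual centre $K$,
$$K(I)\leq\|K\|-\kappa E(K).$$
\end{theorem}

\begin{prop}\label{pr:tri}
Assume that $\kappa_A=4^{-n}\sigma-2\theta>0$ and that the image of $I$ in $R/\fm_AR$ has order at most $\lambda_1+\Lambda'$. If $v(I)\leq\|v\|_A$ for every triangular centre $v$, then for every triangular virtual centre $K$,
$$K(I)\leq\|K\|_A-\kappa_AE_A(K).$$
\end{prop}

In both proofs we may approximate $\lambda$ from above by rational vectors, and replace $(I,\lambda)$ by $(I^e,e\lambda)$. So we assume that the $\lambda_i$ are integers divisible by $4p$.

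We begin with the elimination of one variable. Let $(F,v)$ be an algebraically closed valued field with value group $\mathbb R$. A ball $B=\{v(z-\zeta)\geq a\}$ of {\em depth} $a$ defines the Gauss valuation $v_B$ on $F[z]$, with $v_B(z-\zeta)=a$. Let $f=\prod(z-\rho_i)$ have degree $M$, let $J$ be an integer with $M/2<J\leq M$, and put $r=M-J$. For a permutation $\pi$ let
$$C_\pi=\prod_{l=1}^r(\rho_{\pi(2l-1)}-\rho_{\pi(2l)})\prod_{l>2r}(z-\rho_{\pi(l)}).$$
Let $G_i(f)$ be the $i$-th elementary symmetric function of the $C_\pi$. Its degree is at most $i(2J-M)$; let $e_i(f)$ be its coefficient in that degree. The coefficients of $G_i(f)$ are universal integral polynomials in those of $f$.

\begin{lem}\label{lem:cov}
For every ball $B$ of depth $a$,
$$v_B(G_i(f))\geq i(v_B(f)-Ja)+i(2J-M)a,\qquad v(e_i(f))\geq i(v_B(f)-Ja).$$
The last inequality is an equality for some $i$ if $B$ contains at least $J$ roots and each open ball of depth $a$ in $B$ contains at most $J$ roots.
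\end{lem}

\begin{proof}
The inequalities follow from $v(\rho-\rho')\geq v_B(z-\rho)+v_B(z-\rho')-a$. Suppose $B$ contains $J+t$ roots. Since $t\leq J$ and no open ball contains more than $J$ of them, we can form $t$ disjoint pairs of roots lying in distinct open balls. Pair each of the $r-t$ roots outside $B$ with one of the remaining roots in $B$. The leading coefficient of the resulting $C_\pi$ has value $v_B(f)-Ja$. Finally, the least value of the leading coefficients of the $C_\pi$ is $\min_iv(e_i(f))/i$.
\end{proof}

Now put $j=\lambda_1$ and $m=5\lambda_1/4$. Let $\fb\subset A[z]$ be an ideal generated by monic polynomials of degree $m$. We use the construction with $M=2m$ and $J=2j$. For a virtual centre $K'$ on $A$, set
$$\Phi_\fb(K')=\min\frac{K'(e_i(f_1f_2))}{2i},$$
the minimum over all $i$ and all monic $f_1,f_2\in\fb$ of degree $m$. A fixed positive multiple of $\Phi_\fb(K')$ is the value at $K'$ of a fixed ideal of $A$.

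\begin{lem}\label{lem:elim}
Let $v'$ be a centre on $A$, extended to a field $F$ as above. Then
$$\Phi_\fb(v')=\sup_B\big(v_B(\fb)-j\cdot\operatorname{depth}B\big),$$
and the supremum is attained if it is finite.
\end{lem}

\begin{proof}
The inequality $\geq$ is Lemma~\ref{lem:cov}. Fix finitely many monic generators of degree $m$. The function of $B$ is piecewise linear on the finite tree of balls containing one of their roots, and it decreases away from this tree. So a finite supremum is attained, say at $B$.

Consider the generators $g$ with $v_B(g)=v_B(\fb)$. By maximality, one of them has at least $j$ roots in $B$, and for each open ball of the same depth in $B$, one of them has at most $j$ roots there. Let $f_1,f_2$ be general affine $k$-combinations of the generators. Each has value $v_B(\fb)$ and at least $j$ roots in $B$. An open ball containing roots of both contains at most $j$ roots of each. As $m\leq2j$, the equality case of Lemma~\ref{lem:cov} applies to $f_1f_2$.
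\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:tri}, assuming Theorem~\ref{th:ineq} for $n-1$]
Choose triangular coordinates $x=(z,x_2,\ldots,x_n)$ with $E_x(K)=E_A(K)=E$. Put $u_i=K(x_i)$, $E'=E(K')$ and $\Psi=K(I)-\|K\|_A$. Then $E_{(x_2,\ldots,x_n)}(K')=E'$, and the weight of $y_1$ is $u_1+E-E'$. By Lemma~\ref{lem:der}(2), $\|(u_2,\ldots,u_n)\|\leq\|K'\|-\lambda_nE'$. So Lemma~\ref{lem:frob} and the hypothesis give
\begin{equation}\label{eq:first}
\Psi\leq-\lambda_1(E-E')+\frac{\lambda_1}2E+\Lambda'E-\lambda_nE'\leq(\lambda_1-\lambda_n)E'-\frac{\lambda_1}4E.
\end{equation}
This settles the case $n=1$. Let $n\geq2$.

By Weierstrass division, $I$ is generated by monic polynomials $f_0,f_1,\ldots$ of degree $m$ in $z$, with $f_0\equiv z^m$ modulo $\fm_A$. Let $\fb\subset A[z]$ be generated by the $x^\beta D^\beta f_i$ with $|\beta|\leq m/p$. It contains $f_0$, so it is generated by monic polynomials of degree $m$.

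\begin{claim}\label{cl:base}
We have $\Phi_\fb(v')\leq\|v'\|$ for every centre $v'$ on $A$.
\end{claim}

\begin{proof}
Suppose that $v'$ violates this. We may assume that its weights are positive. By Lemma~\ref{lem:elim}, it also violates the inequality for $\fc=\fb+\fm_A^N A[z]$ with $N$ large, and $\Phi_\fc$ is finite.

Add $\varepsilon\geq0$ to all the weights of $v'$. Then $\Phi_\fc$ is a concave piecewise linear function of $\varepsilon$, and the norm has slope $\Lambda'$. Increase $\varepsilon$ as long as the slope of $\Phi_\fc$ exceeds $\Lambda'$. If this never stops, the valuation $\ord$ violates the inequality. Thus we may assume one of the following:
\begin{itemize}
\item[(a)] some $e=e_i(g_1g_2)$ computing $\Phi_\fc(v')$ has an initial form $\ini_{v'}(e)$ of order at most $2i\Lambda'$;
\item[(b)] $v'=\ord$.
\end{itemize}

Let $B$, of depth $a$ and centre $\zeta$, attain the supremum in Lemma~\ref{lem:elim}. Then
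\begin{equation}\label{eq:viol}
v_B(\fc)>ja+\|v'\|.
\end{equation}
Since $v_B(f_0)\leq ma$, we get $a>0$, then $v_B(f_0)>0$, and so $v_B(z)>0$. The values of $v'$ on $A$ are discrete, so some $\varphi\in\fm_A$ maximizes $d=v_B(z-\varphi)$, and $0<d\leq a$. Let $v_0$ be the triangular centre extending $v'$ with weight $d$ on $z-\varphi$. Then
\begin{equation}\label{eq:v0}
v_0(\fc)\leq v_0(I)\leq jd+\|v'\|.
\end{equation}
Hence $v_B\neq v_0$, that is, $d<a$.

Let $Y=(Y_2,\ldots,Y_n)$ be coordinates for $v'$. The graded ring of $v_0$ is $k[Y][Z]$, with $Z=\ini(z-\varphi)$. Let $\psi$ be the initial form of $\zeta-\varphi$ in the graded ring of $F$. It has degree $d$, and $\psi\notin k[Y]$ by the choice of $\varphi$. For $g\in A[z]$, the multiplicity of $\psi$ as a root of $\ini_{v_0}(g)$ is the number of roots of $g$ in the open ball of depth $d$ containing $B$.

Choose $g\in\fc$ of degree $m$ with $v_0(g)=v_0(\fc)$. By the choice of $B$, we have $v_B(g)\geq v_0(g)+j(a-d)$. So $\psi$ is a root of $\ini_{v_0}(g)$ of multiplicity at least $j>m/2$. Therefore $\psi$ is purely inseparable over $k(Y)$.

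{\em First case: $\psi\in k(Y)$.} Write $\psi=c/b$ with $b,c$ coprime and weighted homogeneous. Then $b$ is not constant. Under (b), $(bZ-c)^j$ divides $\ini_{v_0}(g)$, so $v_0(\fc)\geq jd+j$, against \eqref{eq:v0}. Under (a), put $G=G_i(g_1g_2)$ and $\Delta=2i(2j-m)$. Lemma~\ref{lem:cov} gives $v_B(G)\geq v'(e)+\Delta a$, so all the roots of $G$ lie in $B$. Hence
$$\ini_{v_0}(G)=\ini_{v'}(e)\,(Z-\psi)^\Delta\in k[Y][Z],$$
and $b^\Delta$ divides $\ini_{v'}(e)$. This contradicts (a), because $2j-m>\Lambda'$.

{\em Second case: $\psi\notin k(Y)$.} Let $Z^q-\gamma$ be the minimal polynomial of $\psi$. Then $q\geq p$ and $\partial\gamma/\partial Y_l\neq0$ for some $l$. Take $f$ among the $f_i$ with $v_0(f)=v_0(I)$, and write $\ini_{v_0}(f)=(Z^q-\gamma)^rU$ with $U(\psi)\neq0$. Then $r\leq m/p$.

Consider the substitution $Y_l\mapsto(1+T)Y_l$ which fixes $z-\varphi$ and the other $Y_i$. Let $f^*$ be the coefficient of $T^r$ in the transform of $f$. Its part of weight $v_0(f)$ takes at $Z=\psi$ the non-zero value $(-Y_l\,\partial\gamma/\partial Y_l)^rU(\psi)$. So $v_B(f^*)=v_0(f)$.

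The substitution adds to each $x_i$ a multiple of $T$ whose coefficients have value at least $v_B(x_i)$. For $z$, this holds because $v_B(z)\leq d$ implies $v'(\varphi)\geq v_B(z)$. Taylor's formula now gives
$$v_0(I)=v_B(f^*)\geq\min_{|\beta|\leq r}v_B(x^\beta D^\beta f)\geq v_B(\fc).$$
This contradicts \eqref{eq:viol} and \eqref{eq:v0}.
\end{proof}

\noindent{\bf\em End of the proof of Proposition~\ref{pr:tri}.}
Put $\kappa'=4^{1-n}\sigma-13\theta/5$, so that $0<\kappa'\leq\lambda_n$. By the claim and Theorem~\ref{th:ineq} for $A$, we have $\Phi_\fb(K')\leq\|K'\|-\kappa'E'$. Each branch of $K$ induces on $A[z]$ a Gauss valuation whose depth is the weight $a$ of $y_1$. So Lemmas~\ref{lem:cov} and~\ref{lem:der}(3) give
$$\Phi_\fb(K')\geq K(\fb)-ja\geq K(I)-\frac mpE-ja.$$
Hence
\begin{equation}\label{eq:second}
\Psi\leq\tfrac54\theta E-\kappa'E'.
\end{equation}
Take the convex combination of \eqref{eq:first} and \eqref{eq:second} with coefficients $\kappa'/\lambda_1$ and $1-\kappa'/\lambda_1$. The coefficient of $E'$ is at most $0$, and we obtain $\Psi\leq-\frac14(\kappa'-5\theta)E\leq-\kappa_AE$.
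\end{proof}

To apply the proposition, we must control triangular centres whose largest weight lies on $A$. For a generic projection, such a centre moves with the projection. We exploit this by differentiating, in the spirit of the Grauert-M\"ulich theorem. A monomial factor takes care of inseparable motions.

Assume the hypotheses of Theorem~\ref{th:ineq}, with $n\geq2$. They imply $p>13\cdot4^n>8n^2$. Put $N=8\theta$ and $\tilde\lambda_i=\lambda_i+N$, and mark with a tilde the quantities attached to $\tilde\lambda$. As $\tilde\sigma\geq\sigma-4N$,
\begin{equation}\label{eq:const}
\tilde\kappa_A\geq4^{-n}\sigma-5\theta=\kappa+N>0.
\end{equation}
Fix coordinates $x$ and put $I_1=(x_1\cdots x_n)^NI$. Choose a countable algebraically closed field $k_0\subset k$ such that $I$ has generators in $k_0[[x]]$. Let $c_2,\ldots,c_n\in k$ be algebraically independent over $k_0$, and set
$$z=x_1,\qquad X_i=x_i-c_iz,\qquad A=k[[X_2,\ldots,X_n]].$$
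The image of $I_1$ in $R/\fm_AR$ has order $\ord I_1\leq|\tilde\lambda|$.

\begin{lem}\label{lem:generic}
Every triangular centre $v$ satisfies $v(I_1)\leq\|v\|^{\sim}_A$.
\end{lem}

\begin{proof}
Otherwise the inequality also fails for $I_2=I_1+\fm^M$ with $M$ large. Only finitely many monomial ideals contain $\fm^M$. So $v(I_2)/\|v\|_A^\sim$ attains a maximum $\rho>1$ at some triangular centre $v$, whose weights are all positive. Denote them by $a$ and $w_2\geq\cdots\geq w_n$, and put $\eta=w_2-a$. We have
$$\|v\|_A^\sim<v(I_1)\leq\|v\|^\sim-NE_x(v)\leq\|v\|_A^\sim+\lambda_1\max(\eta,0)-NE_x(v).$$
Therefore
\begin{equation}\label{eq:eta}
\eta>0,\qquad E_x(v)<p\eta/8.
\end{equation}

Make a general $k_0$-linear change of $x_2,\ldots,x_n$, and the same change of the $c_i$ and $X_i$. (The symbol $E_x$ still refers to the original coordinates.) As in \eqref{eq:tri}, and after dropping terms of high weight, $v$ has coordinates
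$$Y_1=z-\varphi_1(Y_3,\ldots,Y_n),\qquad Y_i=X_i-\varphi_i(Y_{i+1},\ldots,Y_n)\quad(i\geq2),$$
of weights $a,w_2,\ldots,w_n$. The $\varphi_i$ are polynomials without constant term, and $Y_2$ does not occur in $\varphi_1$ because $w_2>a$.

Their coefficients and $c_2$ lie in a function field $F\subset k$ of one variable over an algebraically closed field $F_0\supset k_0(c_3,\ldots,c_n)$, with $c_2\notin F_0$. Let $\tau=\sum t^lD_l:F\to F[[t]]$ be the Taylor expansion with respect to a separating element. Then $\tau c_2-c_2=bt^q+\cdots$, where $b\neq0$ and $q\geq1$ is a power of $p$. Extend $\tau$ to $F[[x]]$ by $\tau x_i=x_i$. It fixes generators of $I_2$. Moreover:
\begin{itemize}
\item[$(*)$] For $l\geq1$, $D_lY_i$ is a polynomial without constant term in the $Y_h$ with $h>\max(i,2)$, except that $D_lY_2$ may also contain a term $b_lY_1$. Here $b_l=0$ for $l<q$ and $b_q\neq0$.
\end{itemize}
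For a monomial $Y^\gamma$ occurring in $D_lY_i$, call $v(Y_i)-v(Y^\gamma)$ its {\em loss}.

{\em Step 1: the losses in $D_lY_i$ are at most $l\eta/q$.}
Let $\varepsilon>\eta/q$. Let $K$ be the valuation on $k[[t,x]]$ which is monomial in $t,\tau Y_1,\ldots,\tau Y_n$ with weights $\varepsilon,a,w_2,\ldots,w_n$. It is a branch over $R$, and $K(I_2)\geq v(I_2)$. Since $q\varepsilon+a>w_2$, we may replace $\tau Y_2$ by $\tau Y_2+(\tau c_2-c_2)\tau Y_1\in A[[t]]$. So $K$ is triangular.

Proposition~\ref{pr:tri}, applied to $I_2$ and $\rho\tilde\lambda$, gives $E_{x'}(K)=0$ for some coordinates $x'$. Setting $t=0$ shows that $v\geq K$ on $R$. Thus $E_{x'}(v)=0$ and $v=K$ on $R$, by Lemma~\ref{lem:der}(4). By the same lemma, $K$ is monomial in $(t,Y)$. As $K(\tau Y_i)=v(Y_i)$, the losses are at most $l\varepsilon$. Now let $\varepsilon$ tend to $\eta/q$.

Define weights $\nu$ by $\nu(Y_1)=0$ and $\nu(Y_2)=-1$, and for $i\geq3$ let $\nu(Y_i)$ be the number of distinct values among $w_2,\ldots,w_n$ which exceed $w_i$. Call $\nu(Y^\gamma)-\nu(Y_i)$ the {\em rise} of a monomial of $D_lY_i$. By $(*)$, rises are non-negative, and a monomial of positive loss has rise at least $1$.

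{\em Step 2: a monomial of $D_lY_i$ with loss $l\eta/q$ has rise at least $3l/(4q)$.}
Let $v_1$ be the centre with coordinates $Y$ and weights $v(Y_i)+\eta\nu(Y_i)$. By Step~1, $D_l$ does not lower $v_1$ for $l\leq q$. The same holds for $l<pq$, since $D_l$ is then a constant multiple of a product of operators $D_{p^e}$ with $p^e\leq q$.

We have $v_1(x_i)\geq v(x_i)-\eta$, because $v_1(Y_2)=w_2-\eta$ and $v(x_i)\leq w_2$. So \eqref{eq:eta} gives
$$E_1:=E_x(v_1)\leq E_x(v)+n^2\eta\leq p\eta/4.$$
Let $\alpha:F[[x]]\to F[[x,t]]$ act as $\tau$ on $F$ and send $Y_i$ to $\sum_{l<pq}t^lD_lY_i$. It does not lower $v_1$, even if $t$ has weight $0$. Also $H_i=\alpha(x_i)-x_i$ is divisible by $t^{pq}$.

Give $t$ the weight $E_1/(pq)$. Then $H_i$ has weight at least $v_1(x_i)+E_1$. By Lemma~\ref{lem:der}(3), the map $T:g\mapsto g(x+H)$ does not lower weights. As $T$ is the identity modulo $t$, neither does $T^{-1}$, nor $\tau=T^{-1}\alpha$. For a monomial of $D_lY_i$ this says that $\text{loss}-\eta\cdot\text{rise}\leq l\eta/(4q)$, which proves Step~2.

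{\em Step 3: a better centre.}
Let $\bar\tau:F[Y]\to F[Y,t]$ be the $F$-algebra homomorphism obtained from $\tau$ by keeping in $D_lY_i$ only the monomials of loss $l\eta/q$. By Step~1, it fixes $P=\ini_v(f)$ for every $f\in k_0[[x]]$. Put
$$\nu'(t)=-1/q,\quad\nu'(Y_1)=0,\quad\nu'(Y_2)=-1,\quad\nu'(Y_i)=2\nu(Y_i)\ \ (i\geq3).$$
Consider a term $t^lY^\gamma$ of $\bar\tau Y_i-Y_i$, other than the term $b_qt^qY_1$ of $\bar\tau Y_2$. It has $\nu(Y^\gamma)\geq1$. So $\nu'(Y^\gamma)-\nu'(Y_i)$ is at least $3/2$ times the rise, and exceeds $l/q$ by Step~2.

Hence the part of $P$ of lowest $\nu'$-weight is invariant under $Y_2\mapsto Y_2+b_qt^qY_1$, and so does not involve $Y_2$. Thus $\nu'(P)\geq0$. Adding $\varepsilon\nu'$ to the weights of $v$, for small $\varepsilon>0$, therefore does not decrease $v(I_2)$. Let $r$ be the last index with $w_r=w_2$. The norm $\|v\|^\sim_A$ changes by at most
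$$\varepsilon\Big(-\tilde\lambda_r+2\sum_{i>r}(i-r)\tilde\lambda_i\Big)\leq\varepsilon\tilde\lambda_r\Big(-1+2\sum_{h\geq1}h5^{-h}\Big)<0.$$
This contradicts the maximality of $\rho$.
\end{proof}

\begin{proof}[\bf\em End of the proof of Theorem~\ref{th:ineq}]
For $n=1$ the theorem follows from Proposition~\ref{pr:tri}. For $n\geq2$, choose $x$ above with $E_x(K)=E(K)$. By Lemma~\ref{lem:der}(1), we can choose the $c_i$ so that $K$ is triangular and $y_1$ has the largest weight. Lemma~\ref{lem:generic} and Proposition~\ref{pr:tri} give
$$K(I)+N|w|-NE(K)\leq K(I_1)\leq\|K\|+N|w|-\tilde\kappa_AE_A(K).$$
We conclude by \eqref{eq:const}, since $E_A(K)\geq E(K)$.
\end{proof}

\section{Proof of the Theorems}\label{sec:proof}

From now on $n$ is as in Theorem~\ref{th:HS}, and $\ell=2n+1$. Fix an infinite decreasing sequence of positive numbers $\lambda_i$, linearly independent over $\mathbb Q$, with $\lambda_i$ close to $(5^{\ell-i+1}-1)/4$ for $i\leq\ell$. In $M$ variables we use its first $M$ terms. Since $p>20^{\ell+1}$, the constant $\kappa$ of Theorem~\ref{th:ineq} is positive for $M\leq\ell$. Call a non-zero ideal of a power series ring {\em small} if, in suitable coordinates, it is generated by series in at most $\ell$ variables.

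\begin{prop}\label{pr:unique}
Let $I\subset R$ be a small proper ideal, generated by $I_0\subset R_0=k[[x_1,\ldots,x_e]]$ with $e\leq\ell$.
\begin{enumerate}
\item We have $\mu(I)=\mu(I_0)$. There is a unique optimal centre $v$ with $v(I)=1$. It is that of $I_0$, with weight $0$ on the other variables. Its weights are rational and determined by $\mu(I)$.
\item Let $K\neq0$ be a branch $R\to L[[y]]$. Then $K(I)\leq\mu(I)\|K\|$. If equality holds, the ideal of the support of $v$ maps into $(y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\mu=\mu(I_0)$. The ordered weights of an optimal centre with $v(I_0)=1$ minimize $\lambda\cdot w$ on a rational polyhedron. By the independence of the $\lambda_i$, they form a vertex and are determined by $\mu$. So two such centres form a virtual centre. Its deficiency is zero by Theorem~\ref{th:ineq} for $\mu\lambda$, and the two centres coincide by Lemma~\ref{lem:der}(4).

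Let $K$ have weights $w_1\geq w_2\geq\cdots$. Substitute general linear forms in $y_1,\ldots,y_e$ for the $y_i$ with $i>e$. This lowers no value and yields a branch over $R_0$. Hence $K(I)\leq\mu\sum_{i\leq e}\lambda_iw_i\leq\mu\|K\|$, and $\mu(I)=\mu$.

If equality holds, then $w_i=0$ for $i>e$. Subtract the linear forms from these $y_i$ and adjoin them to the field $L$. Then $K$ itself is a branch over $R_0$, and its deficiency is zero. So it restricts to an optimal centre of $I_0$. This gives (2). When $K$ is a centre on $R$, it gives the uniqueness in (1), by Lemma~\ref{lem:der}(4).
\end{proof}

In particular, $\mu$ and the optimal centre of a small ideal are compatible with smooth morphisms, and the values of $\mu$ on small ideals are well ordered.

Let $V$ be a smooth $k$-scheme of finite type. A {\em weighted centre} on $V$ is a sequence of ideals $\fa_t$ which \'etale locally have the form $(x^\gamma:\gamma\cdot w\geq t)$, for coordinates $x$ and integers $w_i\geq0$. Its support is $V(\fa_1)$. Following \cite{W}, put
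$$\cB=\Spec_V\mathcal O_V[s,\ \fa_ts^{-t}:t\geq1].$$
This scheme is smooth, with local coordinates $s$ and $x'_i=s^{-w_i}x_i$, and $\Gm$ acts on it. The {\em vertex} is $V(x_i':w_i>0)$, and $\cB_+$ is its complement. The {\em weighted blowing up} is the proper morphism $[\cB_+/\Gm]\to V$.

\begin{prop}\label{pr:global}
Let $I\neq\mathcal O_V$ be an ideal which is small at every closed point.
\begin{enumerate}
\item The function $z\mapsto\mu_z(I)$ on closed points is upper semicontinuous and takes finitely many values. Let $\mu$ be its maximum.
\item There is a unique weighted centre, supported on $W=\{\mu_z(I)=\mu\}$, which induces at each $z\in W$ the optimal centre $v$, scaled to have coprime integer weights.
\item Put $I'=s^{-v(I)}I\mathcal O_\cB$. If $I'$ is small at every closed point, then $\mu(I')<\mu$ on $\cB_+$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For any point $\xi\in V$, define $\mu_\xi$ at a geometric point over $\xi$ with values in an uncountable field. For positive weights $w$, the existence of a centre of weights $w$ with $v(I)\geq1$ is a condition on finite jets. It defines a constructible set, which depends only on the monomial ideal $(y^\gamma:\gamma\cdot w\geq1)$ and grows with it. The set $\{\mu_\xi>t\}$ is the union of these sets for $t\|w\|<1$. By Maclagan's theorem it is a finite union, hence constructible.

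If $z$ is a closed specialization of $\xi$, choose a prime of $\widehat{\mathcal O}_z$ over $\xi$. Taylor expansion at this prime and Proposition~\ref{pr:unique}(2) give $\mu_\xi\leq\mu_z$. So the sets $\{\mu_\xi>t\}$ are closed. As $V$ is Noetherian and the values are well ordered, there are finitely many values. The equality case of Proposition~\ref{pr:unique}(2), with Lemma~\ref{lem:exist}, also shows:
\begin{itemize}
\item[$(**)$] If $\mu_z>0$, the formal germ at $z$ of $\{\mu_\xi\geq\mu_z\}$ lies in the support of the optimal centre at $z$.
\end{itemize}

(2) Let $z\in W$. The inclusion $I\subset(y^\gamma:\gamma\cdot w\geq v(I))$ amounts to a finite system of polynomial equations. By Artin approximation \cite{A}, it holds for coordinates $y$ on an \'etale neighbourhood of $z$. The centre they define is optimal at every point of its support, because $\mu$ is the maximum. By $(**)$, this support is $W$ near $z$. By uniqueness, these local weighted centres descend to $V$.

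(3) The open set $s\neq0$ of $\cB_+$ is smooth over $V\setminus W$, so the assertion holds there. Let $b$ be the point of the vertex over $z\in W$ with $s=0$, and let $v_1$ be the optimal centre of $I'$ at $b$. It is $\Gm$-invariant by uniqueness. So we may replace its coordinates by suitable homogeneous components of them, by Lemma~\ref{lem:der}(4).

The coordinate of degree $-1$ is $s$ times a unit. The others have the form $s^{-w_i}g_i$, where the $g_i$ are coordinates at $z$ with $v(g_i)\geq w_i$. Then $v$ is monomial in $g$, and we may assume $g=x$. Let $e$ and $w'$ be the weights of $s$ and $x'$ for $v_1$. By convexity,
$$v_1(I')\leq\mu\|w'+ew\|-e\,v(I)=\mu\|w'+ew\|-e\mu\|w\|\leq\mu\|w'\|\leq\mu\|v_1\|.$$
The centre with $e=0$ and $w'=w$ has ratio $\mu$. So it is the optimal one, and its support is the vertex. The orbit of any point with $s=0$ has such a point $b$ in its closure. By $(**)$, such a point with $\mu(I')\geq\mu$ lies in the vertex.
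\end{proof}

A sequence of weighted blowing ups of $\cZ$ is given by $\cZ_i=[V_i/\Gm^i]$. Here $V_0=\cZ$, and $V_{i+1}$ is the scheme $\cB_+$ of a $\Gm^i$-stable weighted centre on $V_i$. The strict transform is obtained by saturating with respect to $s$. Smoothness, normal flatness and constancy of the Hilbert-Samuel function are tested on $V_i$. The dimension of $V_i$ grows with $i$, but this is harmless:

\begin{lem}\label{lem:small}
Let $\cB$ be attached to a stable weighted centre on $V_i$. Every nowhere zero $\Gm^i$-stable ideal on a stable open subset of $\cB$ is small at each closed point.
\end{lem}

\begin{proof}
The torus $\Gm^i$ acts on $V_i$ with finite stabilizers, and freely on a dense open set. A stabilizer is diagonalizable, so it acts faithfully on the normal space to the orbit, which has dimension at most $n$. Hence its Lie algebra has dimension at most $n$. The same then holds for the stabilizer $H$ of a point of $\cB$.

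Choose a subtorus whose Lie algebra is complementary to that of $H$. Formally, $\cB$ is the product of this subtorus and a slice of dimension at most $2n+1$. A stable ideal comes from the slice.
\end{proof}

\begin{proof}[\bf\em Proof of Theorem~\ref{th:princ}]
Blow up the centre of Proposition~\ref{pr:global}, replace $I$ by $I'$, and repeat. The centres are stable by uniqueness, and Lemma~\ref{lem:small} provides smallness. The maximum of $\mu$ decreases strictly in a well ordered set, so $I$ eventually becomes the unit ideal. The total transform is then invertible. Compatibility with smooth morphisms follows from Proposition~\ref{pr:unique}(1).

For an arbitrary perfect ground field $k_1$, work over an uncountable algebraically closed extension $k$. The centres are invariant under $\operatorname{Aut}(k/k_1)$, whose fixed field is $k_1$. So they are defined over $k_1$.
\end{proof}

We turn to the Hilbert-Samuel function. For a closed subscheme $X\subset V$ and a closed point $z\in X$, let $P_z$ be the Hilbert series of the tangent cone of $X$ at $z$, multiplied by $(1-t)^{\dim V}$. We order these series lexicographically. The function $P_z$ is invariant under smooth morphisms, is upper semicontinuous, and does not increase under permissible blowing ups. Moreover $X$ is normally flat along a smooth subscheme if and only if $P_z$ is locally constant on it. For these facts see \cite{B,S} and \cite[Chapters~2 and~3]{CoJS}. For small ideals, $P_z$ is the series of a monomial ideal in $\ell$ variables. These series are well ordered, by Maclagan's theorem.

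For a pair $(J,b)$, with $J$ an ideal and $b$ a positive integer, put $\Sing(J,b)=\{\ord J\geq b\}$. A {\em local sequence} is a succession of smooth morphisms, under which $J$ is pulled back, and of blowing ups along smooth subschemes of $\Sing(J,b)$, under which $J$ is pulled back and divided by the $b$-th power of the exceptional ideal. Two pairs are {\em equivalent} if they have the same singular loci after all local sequences. We use two results, valid over perfect fields.
\begin{itemize}
\item (Hironaka \cite{H2}; see also \cite{BGV}.) Let $X$ be nowhere dense in $V$, and let $P$ be the maximum of $P_z$. \'Etale locally, there is a pair which {\em represents} $P$: after every local sequence, its singular locus is the stratum $\{P_z=P\}$ of the strict transform of $X$.
\item (Canonicity Principle \cite{BGV}.) Two pairs are equivalent if and only if the Rees algebras generated by the ideals $\Diff^iJ$ in degrees $b-i$, for $i<b$, have the same integral closure. Here $\Diff^iJ$ is generated by the derivatives of order at most $i$.
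\end{itemize}
So these integral closures glue. A homogeneous component of suitable degree is then a global pair representing $P$, stable under all automorphisms of $(V,X)$. For a pair $(J,b)$ put
$$J^\sharp=\sum_{i<b}(\Diff^iJ)^{b!/(b-i)}.$$
Then $V(J^\sharp)=\Sing(J,b)$, and $v(J^\sharp)/b!$ depends only on the equivalence class of the pair.

\begin{lem}\label{lem:pair}
Suppose that $(J,b)$ represents $P$ and that $I=J^\sharp$ satisfies the hypothesis of Proposition~\ref{pr:global}. Let $w_1$ be the largest weight of its centre. Then the strict transform of $X$ in $\cB$ has $P_z\leq P$ everywhere. The pair $(J',b)$, with $J'=s^{-bw_1}J\mathcal O_\cB$, represents $P$ for it, and $J'^\sharp\supset I'$.
\end{lem}

\begin{proof}
Put $t=v(I)/b!$, so that $v(\Diff^iJ)\geq(b-i)t$. Let $x^\gamma$ occur in $g\in\Diff^iJ$. Write $\gamma=\gamma'+\gamma''$, where $\gamma'$ collects the variables of weight greater than $t$. If $|\gamma'|<b-i$, then $x^{\gamma''}$ occurs in $D^{\gamma'}g$, so $\gamma''\cdot w\geq(b-i-|\gamma'|)t$. Hence replacing each $w_h$ by $\min(w_h,t)$ does not decrease $v(I)$. By optimality, $w_1\leq t$.

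\'Etale locally, let $\cB_e$ have the coordinates $s$ and $s^{-\min(e,w_h)}x_h$. Then $\cB_0=V\times\mathbb A^1$ and $\cB_{w_1}=\cB$. For $e<w_1$, the scheme $\cB_{e+1}$ is a chart of the blowing up of $\cB_e$ along the subscheme defined by $s$ and the coordinates with $w_h>e$. If $x^\gamma$ occurs in $J$, the order of $s^{-eb}x^\gamma$ along this subscheme is
$$\sum_h\gamma_h\min(e+1,w_h)-eb\geq\frac{e+1}{w_1}\,\gamma\cdot w-eb\geq b.$$
So $\cB\to V$ is a local sequence. This proves the assertions on $P$.

The same argument applies to any integer multiple of $w$. If $w_1<t$, then for a suitable multiple, $s^b$ would divide $J'$. The divisor $s=0$ would then lie in the strict transform of $X$, which is impossible. So $w_1=t$. Finally, $D^\beta_{x'}=s^{\beta\cdot w}D^\beta_x$ gives $s^{-(b-i)w_1}\Diff^iJ\subset\Diff^iJ'$. Hence $I'\subset J'^\sharp$.
\end{proof}

\begin{proof}[\bf\em Proof of Theorem~\ref{th:HS}]
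Let $X\subset V_i$ be the current strict transform, and let $U\subset X$ be the open set where the Hilbert-Samuel function is locally constant. Before each step, we set aside the connected components of $X$ contained in $U$ and work on their complement. What remains of $X$ is nowhere dense in $V_i$.

Let $P$ be the maximum of $P_z$, and choose a stable pair $(J,b)$ representing it. Blow up the centre of $J^\sharp$, replace $J$ by $J'$, and repeat. By Lemmas~\ref{lem:small} and~\ref{lem:pair} and Proposition~\ref{pr:global}, the maximum of $\mu(J^\sharp)$ decreases strictly. So after finitely many steps the stratum of $P$ is empty, and the maximum of $P_z$ has dropped. This in turn happens only finitely often. At the end $X=U$, which is (2); its last sentence is \cite[Theorem~1.1]{CPS}.

Each support $W$ is smooth and lies in the stratum of $P$, so $X$ is normally flat along it. Suppose that $z\in W\cap U$. By \cite[Theorem~1.1]{CPS}, $X_{red}$ is smooth near $z$. The function $P_z$ stays constant after permissible blowing ups there, since it is upper semicontinuous and does not increase. So $(J,b)$ is equivalent near $z$ to the pair formed by the ideal of $X_{red}$ and the integer $1$. By Proposition~\ref{pr:unique}(1), the optimal centre of this ideal has support $X_{red}$.

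Thus $W$ contains an irreducible component $Y$ of $X$. By normal flatness, the modules $I_Y^e/I_Y^{e+1}$ are locally free on $Y$, hence zero for large $e$. So $Y$ is a connected component of $X$ contained in $U$, and it has been set aside. This contradiction proves (1). The descent to a perfect ground field is as for Theorem~\ref{th:princ}.
\end{proof}

\begin{proof}[\bf\em Proof of Corollary~\ref{cor:res}]
We use Bergh's theorem \cite{Be}. A smooth stack of finite type over a perfect field, with finite inertia and diagonalizable stabilizers, admits a functorial sequence of blowing ups and root constructions along smooth centres after which its coarse space is smooth. The sequence leaves the locus with trivial stabilizers untouched. These operations, as well as weighted blowing ups, induce projective morphisms of coarse spaces.

If $\cX$ is reduced, then $\cX_r$ is smooth and $\cX_r\to\cX$ is an isomorphism over the smooth locus. Bergh's theorem gives (1).

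For (2), we may assume that the given scheme $X$ is projective. It is birational to a hypersurface in $\mathbb P^{d+1}$, hence by (1) to a smooth projective variety $Y$. The graph of $Y\dashrightarrow X$ is the blowing up of an ideal on $Y$. Apply Theorem~\ref{th:princ} to this ideal, and then Bergh's theorem. The resulting coarse space is smooth and projective, and maps birationally onto $X$.
\end{proof}

\begin{Rk}\label{rk:ex}
The norm cannot be replaced by the lexicographic order on the weights, however large $p$ is.
\end{Rk}

Take $f=x_1^p+x_2^px_3$. The automorphisms $(x_1,x_3)\mapsto(x_1-cx_2,x_3+c^p)$ preserve $f$ and act transitively on the singular locus, which is the $x_3$-axis. At each closed point of the axis, the lexicographically least weights with $v(f)\geq1$ are $(\frac1p,\frac1{p+1},\frac1{p+1})$. The corresponding centre is supported at that point only, so these centres do not glue. For our norm, the weights $(\frac1p,\frac1p,0)$ are better, because $\lambda_2<p\lambda_3$. They define the blowing up of the axis, which resolves $f$.

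\end{document}
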